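# Generic multiplicity one for mean curvature flow, and Huisken's conjecture in $\mathbb R^4$ and $\mathbb R^5$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the mean curvature flow of almost every leaf of a foliation by closed hypersurfaces in $\mathbb R^{n+1}$, with no assumption on entropy, curvature or topology. In every dimension, each point has a multiplicity one tangent flow, and the singular set has parabolic dimension at most $n-1$. Outside a set of zero $(n-4)$-dimensional measure, all singularities are multiplicity one spheres and cylinders. In particular, Huisken's genericity conjecture holds in $\mathbb R^4$ and $\mathbb R^5$. The Allen–Cahn approximation of these flows converges with multiplicity one, also past singularities.

## 1. Introduction

Ilmanen conjectured that tangent flows of embedded mean curvature flows have multiplicity one. Huisken conjectured that generic initial data produce only spherical and cylindrical singularities. The first conjecture is the motivation that Nguyen and Wang [NW] give for their regularity theory of the parabolic Allen–Cahn equation, in which multiplicity is excluded by an entropy bound.

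The best previous results are as follows.

* In $\mathbb R^3$, Bamler and Kleiner [BK] proved Ilmanen's conjecture. With [CCMS, CCS], this gives Huisken's conjecture there. Sun, Wang and Xue [SWX] gave a second proof at the first singular time. Both proofs use Gauss–Bonnet.
* White [Wh2] settled the mean convex case.
* In $\mathbb R^4$ and $\mathbb R^5$, Chodosh, Mantoulidis and Schulze [CMS] proved Huisken's conjecture for entropy at most $2$. Without that bound, their theorem is conditional on a strong multiplicity one conjecture.
* Han and Wang [HW] proved multiplicity one at the first singular time when $\int|A|^n$ stays bounded.
* For $n\ge3$ without further hypotheses, almost every level set flow has unit density and is smooth almost everywhere at almost every time [ES2, I2].

A *cylinder* is a rotation of $S^k(\sqrt{2k})\times\mathbb R^{n-k}$, $1\le k\le n$, with multiplicity one. A singular point is *cylindrical* if one tangent flow there is a shrinking cylinder. Then all of them are [CIM]. A *tame shrinker* is a connected, smooth, embedded, multiplicity one self-shrinker $\Sigma^n\subset\mathbb R^{n+1}$ with bounded area ratios and $\dim(\overline\Sigma\setminus\Sigma)\le n-7$. It is complete if $n\le6$. For a flow $\mathcal M$ and a point $(x_0,t_0)$, write
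$$N_\tau=e^{\tau/2}\big(\mathcal M_{t_0-e^{-\tau}}-x_0\big).$$

**Theorem 1.** *Let $n\geq 2$, and let $\{\Gamma^s\}$ be a smooth foliation of an open subset of $\mathbb R^{n+1}$ by closed connected hypersurfaces. For almost every $s$ the following hold.*

*(a) There is a unit-regular integral Brakke flow $\mathcal M^s$ starting from $\Gamma^s$, unique up to countably many times. Its support is the level set flow. It is smooth, with multiplicity one, outside a closed set of parabolic Hausdorff dimension at most $n-1$.*

*(b) For every point of $\mathcal M^s$ at positive time and every $\epsilon>0$, there is a set $\mathcal G\subset(0,\infty)$ of lower density at least $1-\epsilon$ such that every limit of $N_\tau$, as $\tau\to\infty$ in $\mathcal G$, is a tame shrinker. In particular, every point has a multiplicity one tangent flow.*

*(c) If $n\le4$, every singular point is cylindrical. If $n\ge5$, the non-cylindrical singular points have zero $(n-4)$-dimensional parabolic Hausdorff measure.*

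**Corollary 2 (Huisken's conjecture in $\mathbb R^4$ and $\mathbb R^5$).** *For $n=3,4$, the closed connected embedded hypersurfaces whose flow has only cylindrical singularities form a $C^\infty$-open and dense set. Those whose flow has only finitely many singular points are $C^2$-dense.*

Density is Theorem 1(c). Openness follows from [BL], as recalled in [DHS, §§1–2]. The last assertion follows from [DHS, Theorem 1], which perturbs any flow with only cylindrical singularities to one with finitely many.

**Corollary 3.** *Let $p_\varepsilon$ solve $\partial_tp=\Delta p-\varepsilon^{-2}W'(p)$, $W(p)=\frac14(1-p^2)^2$, with the well-prepared data of [I1, §1.4] for $\Gamma^s$. In every dimension, for almost every $s$ and almost every $t$,*
$$\Big(\tfrac\varepsilon2|\nabla p_\varepsilon|^2+\tfrac1\varepsilon W(p_\varepsilon)\Big)dx\ \rightharpoonup\ \Big(\int_{-1}^1\sqrt{2W}\Big)\,\mathcal H^n\llcorner\operatorname{reg}\mathcal M^s_t .$$

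We do not prove Ilmanen's conjecture for every initial hypersurface. For $n\ge5$ we do not show that the exceptional set in (c) is empty, and at its points (b) controls most scales rather than all.

**Method.** The foliation provides a positive solution $w$ of the linearized flow. It is integrable for almost every leaf, so it grows at most polynomially at small scales. We show that a nearly static sheet on which $w$ grows slowly belongs to a stable minimal hypersurface (§3). Hence almost all necks either dissipate area or make $w$ grow quickly (§4). Neither can happen often enough to bring sheets together (§5). This argument replaces Gauss–Bonnet.

Tracking a separation function along the flow is an idea of [BK]. Comparing instability with spine dimension (§7) comes from [CMS], and sorting points by their good scales comes from [CHN].

## 2. Setting

Put $m=n+1$ and $\Box=\partial_t-\Delta$. Let $P_r(x,t)=B_r(x)\times(t-r^2,t+r^2)$. Spatial integrals are taken over the time slice. We write $\operatorname{av}_I$ for the average over a time interval $I$, and $3I$ for the concentric interval of triple length. All hypersurfaces have area ratios at most $\Lambda$.

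On an embedded flow $M$ that starts at time $0$, define
$$Z(x,t)=\sup_{y\in M_t\setminus\{x\}}\frac{2|\langle y-x,\nu(x)\rangle|}{|y-x|^2},\qquad r(X)=\sup\{r\le\sqrt t:\ Z\le1/r\text{ on }M\cap P_r(X)\}.$$
The *regularity scale* $r$ is $1$-Lipschitz in the parabolic metric. For Brakke flows we also require smoothness and multiplicity one in $P_r(X)$. We use Brakke compactness freely, as well as the fact that convergence is smooth near smooth multiplicity one points of the limit [Wh3].

### Stable varifolds

Let $q=0$ or $q=|x|^2/4$. A varifold is *$q$-stationary* if it is stationary for $\int e^{-q}$. It is *$\gamma$-stable* if
$$\int|A|^2\phi^2e^{-q}\le\int(|\nabla\phi|^2+\gamma\phi^2)e^{-q}$$
for all $\phi$ compactly supported in its smooth part.

**Theorem W** (Wickramasekera [Wi, §18]). *Let $V$ be a $q$-stationary, $\gamma$-stable integral $k$-varifold of codimension one. Suppose its tangent cones are multiples of hyperplanes at $\mathcal H^{k-1}$-almost every point. Then its support is smooth outside a closed set of dimension at most $k-7$. A sequence of such varifolds, with fixed $\gamma$ and locally bounded mass, subconverges to another one. The convergence is smooth, possibly with multiplicity, off the singular set of the limit.*

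The result in [Wi] is stated for stable varifolds without classical singularities in a Riemannian manifold. Our tangent cone hypothesis excludes classical singularities. To remove $\gamma$, consider $V\times\mathbb R$ with the weight $e^{az-q}$, which is area for a conformal metric. Since $\int\phi_z^2e^{az}\ge\frac{a^2}4\int\phi^2e^{az}$, this product is stable when $a^2/4\ge\gamma+\frac12$.

### Approximation

We may restrict $s$ to a compact interval and rescale it. Choose a smooth $u_0$ that equals $s$ on these leaves, is a monotone function of the parameter on the remaining leaves, and is locally constant outside a compact union of leaves. We may assume $|Du_0|\le\frac12$.

Let $u$ be the level set solution with data $u_0$. Let $M^{\varepsilon,s}\subset\mathbb R^{m+1}$ be the smooth graphical flow $\operatorname{graph}((u^\varepsilon-s)/\varepsilon)$ with $u^\varepsilon(\cdot,0)=u_0$. Then $u^\varepsilon\to u$ locally uniformly [ES1]. These flows are asymptotically planar. Their area ratios are uniformly bounded, by the coarea formula at $t=0$ and Huisken's monotonicity formula.

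The function $w=\nu_{m+1}/\varepsilon=(\varepsilon^2+|Du^\varepsilon|^2)^{-1/2}\ge1$ solves $\Box w=|A|^2w$. So $f=\log w\geq0$ satisfies
$$\Box f=E:=|\nabla f|^2+|A|^2.\tag{2.1}$$
For $\phi\ge0$, a change of variables gives
$$\int ds\int_{M^{\varepsilon,s}_t}\phi\,w\le\int_{\mathbb R^{m+1}}\phi .\tag{2.2}$$

Fix $\varepsilon_i\to0$ and a time $T_1$ well beyond extinction, and put
$$\mathcal I_i(s)=\int_0^{T_1}\int_{M^{\varepsilon_i,s}_t}(1+|x|)^{-m-2}w .$$
Call $s$ *admissible* if $\liminf_i\mathcal I_i(s)<\infty$ and $s$ is not a local extreme value of $u$. There are only countably many local extreme values. So almost every $s$ is admissible, by (2.2) and Fatou's lemma. An *approximating sequence* $M^i$ is a convergent subsequence of $M^{\varepsilon_i,s}$ along which $\mathcal I_i(s)$ is bounded.

**Lemma 2.1.** *For admissible $s$, all approximating sequences have the same limit $\mathcal M^s\times\mathbb R$, up to countably many times. The flow $\mathcal M^s$ is unit-regular, has support $\{u=s\}$, and is regular almost everywhere at almost every time.*

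*Proof.* The limit is supported in $\{u=s\}\times\mathbb R$. If it missed a point of this set, the $M^i$ would miss a neighbourhood of that point, and $s$ would be a local extreme value.

At $t=0$, Taylor's formula gives $Z\le\|D^2u_0\|_\infty w$. By [ALM, Theorem 2], $Z$ is a viscosity subsolution of $\Box Z=|A|^2Z$. The computation there is local at the pair of points, and $Z\to0$ at infinity. Hence $Z\le Cw$ for all time.

Thus points of $\{w\le j\}$ are touched from above and below by balls of radius $1/(Cj)$. In small balls this set therefore lies on a single graph with small Lipschitz constant, so its limit measure has density at most one. For almost every $t$, along a subsequence, $\{w>j\}$ has local mass $O(1/j)$. The limit therefore has unit density for almost every $t$, and Brakke's theorem [Br, KT] gives the stated regularity.

A flow with these properties is determined by its support. This gives uniqueness of the limit and its invariance under vertical translation. ∎

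Fix a point of $\mathcal M^s\times\{0\}$ at positive time and translate it to the spacetime origin. Put
$$\rho=(4\pi|t|)^{-m/2}e^{-|x|^2/4|t|},\qquad v=\vec H+\frac{x^\perp}{2|t|}.$$
Huisken's formula, applied to $\min(f,a)$, gives for $t'<t<0$
$$\int_{t'}^t\int_{\{f<a\}}E\rho\ \le\ \int_{M^i_t}\min(f,a)\rho+a\int_{t'}^t\int|v|^2\rho\ \le\ Ca.\tag{2.3}$$

**Lemma 2.2.** *There is $K$, independent of $i$ and $J\ge1$, such that in the region $\{|x|\le2^{J+1},\ t\le-4^{-J}\}$,*
$$f\le KJ\ \text{ wherever } r\ge2^{-J},\qquad \iint_{\{f>KJ\}}|A|^{3/2}\rho\le2^{-J}.$$

*Proof.* The first bound follows from the local maximum estimate for $w$ and the bound on $\mathcal I_i$. In the region, $\{a<f\le a+1\}$ has $\rho$-measure at most $2^{CJ}e^{-a}$. Apply Hölder's inequality and (2.3) on each of these sets, and sum over $a\ge KJ$. ∎

## 3. Static limits

**Lemma 3.1.** *Let smooth properly embedded hypersurfaces in a ball $\Omega\subset\mathbb R^{m+1}$ have $\int|A|^{3/2}$ bounded and converge to a $q$-stationary integral varifold $V$.*

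*(a) If $\int|A|^{3/2}\to0$, then $V$ is a locally finite sum of hyperplanes, no two of which cross in $\Omega$.*

*(b) At $\mathcal H^{m-1}$-almost every point, all tangent cones of $V$ are multiples of hyperplanes.*

*(c) Suppose $q=0$, $\int|H|\to0$, and $V=|P|+V'$ with $P$ a hyperplane. Then at no point of $P$ does $V'$ have a nonzero tangent cone supported in a hyperplane orthogonal to $P$.*

*Proof.* (a) For every smooth function $\chi$ of the tangent plane, $\chi V$ is stationary. Disintegrate $V$ over the Grassmannian. Almost every fibre measure is then invariant under translation along its own plane. Since $V$ is integral, it is a locally finite sum of hyperplanes.

To exclude a crossing of $P_1$ and $P_2$ we slice, as in [TW]. Rescale about a common point, and let $z$ be the projection to $P_1\cap P_2$. Let $\chi$ cut off near the direction of $P_1$, and let $\phi$ cut off near $0$ in the transverse $2$-plane.

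Take $e_1\perp P_1$ and $e_a\in P_1\cap P_2$. The tangent fields $e_a-(\nu_a/\nu_1)e_1$ project to $e_a$ and have divergence $O(|A|)$ on $\operatorname{spt}\chi$. So the $z$-projection of $\chi\phi\,\mathcal H^m$ has density bounded in $BV$. This density therefore converges in $L^1$ to a positive constant. The same holds for $P_2$.

Thus most slices $\{z=\text{const}\}$ contain points near $0$ with tangent planes near $P_1$ and near $P_2$. By the coarea formula, $\int|A|\to0$ along most slices. Such a slice contains two nearly straight arcs that cross, contradicting embeddedness.

(b) Let $\alpha$ be a limit of the measures $|A|^{3/2}\mathcal H^m$. Outside a set of dimension at most $m-\frac32$ we have $\alpha(B_s(y))=o(s^{m-3/2})$. At such a point $y$, (a) applies to every tangent cone.

(c) Let $P=\{x_{m+1}=0\}$ and $g=|\nabla x_{m+1}|$. Let $\Phi_\epsilon(x_{m+1})$ increase from $0$ to $1$ on $[0,\epsilon]$. For a test function $\phi\ge0$, stationarity gives
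$$\sigma(\phi):=-\int_{\{x_{m+1}>0\}}\nabla x_{m+1}\cdot\nabla\phi\,dV=\lim_{\epsilon\to0}\int\Phi_\epsilon'\,g^2\phi\,dV.$$
The left side converges under a blow-up to a cone as in (c), and is nonzero for that cone. So it suffices to prove $\sigma=0$.

On the Grassmann bundle, the measures $|A|\mathcal H^m$ subconverge to $aV$ with $a\in L^{3/2}(V)$. Let $\chi=\chi(g)$ vanish for $g\le b$, equal $1$ for $g\ge2b$, and satisfy $|\chi'|\le2/b$. Apply the divergence theorem to $(1-\chi)\Phi_\epsilon\phi\,e_{m+1}$ on the smooth hypersurfaces and pass to the limit:
$$\int(1-\chi)\Phi'_\epsilon g^2\phi\,dV\le Cb+C\int_{\{b\le g\le2b\}}a\,dV.$$
This tends to $0$ with $b$, uniformly in $\epsilon$.

Now fix $b$ and put $\lambda=|\chi'|aV$. If $\xi$ is a cutoff equal to $1$ near $P\cap\operatorname{spt}\phi$, the same computation gives
$$\limsup_{\epsilon\to0}\int\chi\Phi_\epsilon'g^2\phi\,dV\le C\int\chi(\xi+|D\xi|)\,dV+C\int\xi\,d\lambda .$$
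Neither $\chi V$ nor $\lambda$ charges $P$. It remains to find $\xi$, supported arbitrarily near $P$, with $\int\chi|D\xi|\,dV$ small.

Let $y\in P$ be as in (b), and put $\mu(s)=\int_{B_s(y)}\chi\,dV$. The set $\{g\ge b\}$ has mass $o(s^m)$ in $B_s(y)$. So the Michael–Simon and Hölder inequalities give
$$\mu(s)\le o(1)\big(s\lambda(B_{2s})+\mu(2s)\big).$$
It follows that
$$\liminf_{s\to0}\frac{\mu(10s)}{s\,(\lambda(B_s)+s^m)}=0.$$
Indeed, otherwise both $\mu(s)\le o(1)\mu(20s)$ and $\mu(10s)\ge cs^{m+1}$ hold for all small $s$, which is impossible.

By Vitali's lemma, such points are covered by small balls $B_{5s}$ with $\sum\mu(10s)/s$ arbitrarily small. The remaining points of $P$ are covered by balls with $\sum s^{m-1}$ arbitrarily small. Take a finite subcover, and let $\xi$ be the maximum of the corresponding cutoffs. ∎

We now consider flows with normal velocity $v=\vec H+(Dq)^\perp$. For $q=|x|^2/4$ these are rescaled mean curvature flows. With $\mathcal L=\Delta-\nabla q\cdot\nabla$, equation (2.1) becomes $(\partial_t-\mathcal L)f=E$. The measure $e^{-q}\mathcal H^m$ evolves at the rate $-|v|^2$. In the rest of this section, integrals carry the weight $e^{-q}$.

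A *static sequence* is a sequence of such smooth embedded flows, with functions $f$, defined on intervals $3I_i$, such that
$$|I_i|\to\infty,\qquad|I_i|\int_{3I_i}\int_{B_R}|v|^2\to0\quad\text{for every }R .$$
By Cauchy–Schwarz and Allard compactness, a subsequence converges, uniformly in $t\in2I_i$, to a single $q$-stationary integral varifold $V$. The supports converge too. The convergence is smooth near the set $\operatorname{reg}_1V$ of smooth multiplicity one points.

We say that $p\in\operatorname{reg}_1V$ has *growth at most $\gamma$* if there are points $(x_i,t_i)$ and $(x_i',t_i')$ of the flows with the following properties. The times lie in $I_i$, and $t_i'-t_i\to\infty$. Both $x_i$ and $x'_i$ converge in the component of $\operatorname{reg}_1V$ containing $p$. Finally,
$$f(x_i',t_i')-f(x_i,t_i)\le(\gamma+o(1))(t'_i-t_i).$$

Suppose a piece of a flow is a graph of bounded geometry over a fixed disc. Let $\bar f(t)$ and $\bar E(t)$ be the averages of $f$ and $E$ in graph coordinates, with weight $(1-|y|^2)^2$ on the normalized disc. One integration by parts gives
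$$|\bar f'-\bar E|\le C\bar E^{1/2},\qquad\text{hence}\qquad\bar f'\ge\tfrac12\bar E-C.\tag{3.1}$$

**Proposition 3.2.** *Consider a static sequence with $\operatorname{av}_{I_i}\int|A|^{3/2}$ locally bounded in an open set $\Omega$. Suppose $p\in\Omega\cap\operatorname{reg}_1V$ has growth at most $\gamma$. Then $p$ lies on a connected, $q$-stationary, $\gamma$-stable hypersurface $U\subset\Omega$ with $|U|\le V$ and $\dim(\Omega\cap\overline U\setminus U)\le m-7$.*

*Proof.* We isolate the part of the flow on which $f$ is close to its value near $p$.

Take $\bar f$ on a disc around $p$. By the Harnack inequality for $w=e^f$, there is an interval $I$ of length $L\to\infty$ with $\operatorname{av}_I\bar f'\le\gamma+o(1)$. By (3.1), $\operatorname{av}_I|\bar f'|\le C$. Put $F=f-\bar f(t)$.

Let $\phi$ be an ambient test function, let $\Phi'=\chi^2$, and put $\psi=\chi(F)\phi$. Differentiating $\int\Phi(F)\phi^2$ gives
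$$\int\psi^2|A|^2+|\psi\nabla f-\nabla\psi|^2=\int\big(|\nabla\psi|^2+\bar f'\psi^2\big)+\frac d{dt}\int\Phi\phi^2-\int\Phi\,(v\cdot D\phi^2-|v|^2\phi^2).\tag{3.2}$$
Over any subinterval of $I$, the last two terms integrate to at most $C_\phi\sup|\Phi|$.

First take $\chi=\operatorname{sech}(F/L)$. Then $|\Phi|\le L$, and the term $|\nabla\chi|\le\chi|\nabla f|/L$ can be absorbed. This gives
$$\operatorname{av}_I\int_{B_R\cap\{|F|\le L\}}E\le C_R .$$
Put $\epsilon=(\log L)^{-1/2}$ and let $R\to\infty$ slowly. By pigeonholing over dyadic $h\in[L^{1/4},L^{1/2}]$, we can choose $h$ so that
$$T(t):=\int_{B_R\cap\{h\le|F|\le2h\}}(1+|\bar f'|+E)\qquad\text{satisfies}\qquad\operatorname{av}_IT\le\epsilon .$$

Divide $I$ into equal intervals of length comparable to $h\epsilon^{-1/4}$. Let $I'$ be one that minimizes the average of $\bar f'+\epsilon^{-1/2}T$. By (3.1),
$$\operatorname{av}_{I'}\bar f'\le\gamma+o(1),\qquad\operatorname{av}_{I'}(|\bar f'|+\bar E)\le C,\qquad\operatorname{av}_{I'}T\le C\epsilon^{1/2}.$$

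Now let $\chi$ be a standard cutoff equal to $1$ on $[-h,h]$ and supported in $[-2h,2h]$. The equation for $f$ gives
$$\Big|\frac d{dt}\int\chi^2\phi\Big|\le\frac{C}hT+C\int_{\operatorname{spt}\phi}(|v|+|v|^2).$$
The integral of the right side over $I'$ tends to zero. So the measures $\chi^2\mathcal H^m$ subconverge, uniformly in $t\in I'$, to a single measure.

Choose a time in $I'$ at which $T\to0$ and $v\to0$ in $L^2_{\rm loc}$. By the coarea formula there is $a\in[h,2h]$ with $\mathcal H^{m-1}(\{|F|=a\})\to0$ locally. Allard compactness, applied to $\{|F|<a\}$, shows that the limit measure is the weight of a $q$-stationary integral varifold $V_0\le V$. Its support contains $p$, because $F$ is bounded in averaged $L^2$ near $p$ by the Poincaré inequality.

The time-averaged varifolds weighted by $\chi^2$ also converge to $V_0$. Indeed, their limit has the same weight and is dominated by $V$.

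Average (3.2) over $I'$. Since $h/|I'|\to0$ and $\operatorname{av}_{I'}\int|\nabla\chi|^2\to0$ locally,
$$\limsup\ \operatorname{av}_{I'}\int\chi^2\phi^2|A|^2\le\int(|\nabla\phi|^2+\gamma\phi^2)\,dV_0 .$$
The left side dominates $\int\phi^2|A|^2dV_0$ over the smooth part of $V_0$. To see this, let $\Pi$ be the tangent projection, so that $|\nabla\Pi|^2=2|A|^2$. For a test tensor $Y$ supported off $\operatorname{sing}V_0$, integration by parts shows that $\operatorname{av}_{I'}\int\chi^2Y\cdot\nabla\Pi\to\int Y\cdot\nabla\Pi\,dV_0$. The claim follows by $L^2$ duality.

So $V_0$ is $\gamma$-stable. Lemma 3.1(b) applies to $V$ in $\Omega$, and its conclusion passes to $V_0\le V$. Apply Theorem W, and let $U$ be the smooth component of $V_0$ through $p$. ∎

## 4. Sheets and necks

In this section $M$ is a smooth embedded mean curvature flow with a solution $f$ of (2.1). A pair $(y,I)$ is *$\delta$-quiet at scale $\ell$* if
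$$|I|\ge\ell^2/\delta,\qquad|I|\int_{3I}\int_{B_{\ell/\delta}(y)}H^2\le\delta\ell^{m+2}.$$
It is then $a^{-m-2}\delta$-quiet at scale $a\ell$ for $a\le1$. After rescaling, quiet pairs with $\delta\to0$ form a static sequence.

Compactness therefore gives a small constant $c_0(m)$ with the following property. Suppose $Y=(y,t)\in M$ with $t\in I$, and $(y,I)$ is $\delta$-quiet at scale $r(Y)$ with $\delta$ small. Then throughout $2I$ the flow in $B_{10c_0r(Y)}(y)$ is one graph of small slope and bounded geometry. On it, $r$ is comparable to $r(Y)$. Its displacement is $o(r(Y))$ as $\delta\to0$.

Call $Y$ *$(\gamma,I)$-slow* if there are two points $(y_1,t_1),(y_2,t_2)$ of $M$ in $B_{c_0r(Y)}(y)\times I$ with $t_2-t_1=|I|/2$ and
$$f(y_2,t_2)-f(y_1,t_1)\le\gamma\, r(Y)^{-2}(t_2-t_1).$$

Let $D(x,t)$ be the least positive critical value of $|x-\cdot|$ on $M_t$. The definition of $Z$ gives $D\ge r$. For $0<\beta<1$, let $\mathcal S_\beta\subset M$ be the open set of points near which $D$ is Lipschitz and satisfies
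$$D\le5r,\qquad|\nabla D|\le1,\qquad\Box D^\beta\ge0\ \text{ weakly}.$$
Put $\mathcal N_\beta=\{Y\in M:\ M\cap P_{c_0r(Y)}(Y)\not\subset\mathcal S_\beta\}$.

Take a Whitney partition of unity at scale $c_0r/10$. Let $\chi$ be the sum of those members whose support on $M$ lies in $\mathcal S_\beta$. Let $\tilde r\in[r,5r]$ be a regularization of $r$. Then $d=\chi D+(1-\chi)\tilde r$ equals $D$ near every point outside $\mathcal N_\beta$. Since $\Box D\ge-1/D$ on $\mathcal S_\beta$,
$$r\le d\le5r,\qquad|\nabla d|\le C,\qquad\Box d^\beta\ge-C\beta\,d^{\beta-2}\mathbf 1_{\mathcal N_\beta},\tag{4.1}$$
with $C=C(m)$ independent of $\beta$.

**Lemma 4.1.** *Given $\Lambda_1$, there are $\beta,\kappa,\delta_1>0$ with the following property. Suppose $Y=(y,t)$ has $r(Y)=1$ and $t\in I$, that $(y,I)$ is $\delta_1$-quiet at scale $1$, and that $Y$ is $(1,I)$-slow. If*
$$\operatorname{av}_I\int_{B_{100}(y)}|A|^{3/2}\le\Lambda_1\qquad\text{and}\qquad\operatorname{av}_I\int_{B_{c_0}(y)}|A|^2\le\kappa,$$
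*then $Y\notin\mathcal N_\beta$.*

*Proof.* Take counterexamples with $y=0$ and $\beta,\kappa,\delta_1\to0$. Choose points $X_i\in P_{c_0}(Y_i)\setminus\mathcal S_\beta$ of the flows whose positions converge to some $x$.

The hypersurface $U$ of Proposition 3.2 is flat near $0$. By analyticity it is a hyperplane $P$ in $B_{100}$. Write $V=|P|+V'$ and $\ell=\operatorname{dist}(x,\operatorname{spt}V')>0$. Smooth convergence in $B_\ell(x)$ gives $\liminf r(X_i)\ge\ell/4$. In particular $\ell\le8$.

At a point $z\in\operatorname{spt}V'$ nearest to $x$, the tangent cones of $V'$ lie in a half-space. They are therefore multiples of $(x-z)^\perp$. Lemma 3.1(c) now shows that $z\notin P$.

So in a ball slightly larger than $B_\ell(x)$, the flows consist of a nearly flat graph over $P$ and a remainder that stays a definite distance from $P$. Near $X_i$, the function $D$ is the distance to this remainder. It is Lipschitz and semiconcave, with $|\nabla D|\le1$ and $D\le5r$. For $x'$ on the graph and a nearest point $z'$ of the remainder, the number $a=|\nu(x')\cdot\nu(z')|$ has a positive lower bound independent of $i$.

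Couple the tangent planes at $x'$ and $z'$ by the smallest rotation, and move both points by mean curvature. This gives an upper barrier for $D^2$ with $\Box D^2=-4(1-a)$ and $|\nabla D|^2=1-a^2$. Hence
$$\Box D^\beta\ge\beta D^{\beta-2}(1-a)\big(2a-\beta(1+a)\big)\ge0$$
once $\beta\le a$. Thus $X_i\in\mathcal S_\beta$ for large $i$, a contradiction. ∎

**Lemma 4.2.** *There is $\kappa_0(m,\Lambda)>0$ with the following property. Given $\kappa,\eta>0$ there is $R$, and given also $\Lambda_2$ there are $\gamma,\delta_2\in(0,1)$, such that the following holds. Suppose $(0,I)$ is $\delta_2$-quiet at scale $1$ and*
$$\mathcal A:=R^{3/2-m}\operatorname{av}_I\int_{B_{4R}}|A|^{3/2}\le\Lambda_2 .$$
*Let $\mathcal Z$ be the set of $(\gamma,I)$-slow points $Y=(y,t)\in B_R\times I$ with $\frac12\le r(Y)\le1$ and*
$$\operatorname{av}_I\int_{B_{c_0r(Y)}(y)}|A|^2\ge\kappa\, r(Y)^{m-2}.\tag{4.2}$$
*Then $\iint_{\mathcal Z}1\le\eta R^{m-2}|I|$. If $\mathcal Z\ne\emptyset$, then also $\mathcal A\ge\kappa_0$.*

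*Proof.* We first record two facts about stable minimal hypersurfaces $U\subset B_4$ whose singular set has dimension at most $m-7$.

(i) $\int_{U\cap B_2\cap\{|A|\ge k\}}|A|^2\to0$ as $k\to\infty$, uniformly in $U$. Indeed, by Theorem W any sequence subconverges smoothly outside balls with $\sum s^{m-2}$ arbitrarily small. On these balls, stability gives $\int_{B_s}|A|^2\le Cs^{m-2}$.

(ii) There are $\kappa_0$ and $k_0$ such that $|A_U|\le k_0$ in $B_2$ whenever $|U|$ is dominated by a limit of embedded hypersurfaces with $\int_{B_4}|A|^{3/2}\le\kappa_0$. Otherwise, by Lemma 3.1(a), a sequence of counterexamples converges to disjoint hyperplanes. By Theorem W the convergence is smooth, a contradiction.

Now fix $R$ large, and suppose the lemma fails along a sequence with $\gamma,\delta_2\to0$. Take maximal $1$-separated sets of positions of points of $\mathcal Z$, with limits $p_1,\dots,p_l$.

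By Proposition 3.2, each $p_a$ lies on a stable hypersurface $U_a\subset B_{4R}$. By (4.2), the integral of $|A|^2$ over $U_a\cap B_{c_0}(p_a)\cap\{|A|\ge c\sqrt\kappa\}$ is at least $c\kappa$. Distinct $U_a$ overlap in null sets, and each has mass at least $cR^m$. So there are at most $C\Lambda$ of them.

Rescale by $1/R$. If $R$ is large in terms of $\kappa$ and $\eta$, fact (i) makes $l/R^{m-2}$ as small as we wish, and fact (ii) gives $\mathcal A\ge\kappa_0$. Both conclusions thus hold along the sequence, a contradiction. ∎

## 5. Most of the mass is regular at most scales

Fix an admissible $s$ and a point of $\mathcal M^s\times\{0\}$ at positive time, translated to the origin. Let $\mu_a(\tau)$ be the $\rho$-mass, at time $t=-e^{-\tau}$, of the points of $\mathcal M^s\times\mathbb R$ that are singular or have $r<a\sqrt{-t}$.

**Proposition 5.1.** $\displaystyle\lim_{a\to0}\ \limsup_{T\to\infty}\frac1T\int^T\mu_a(\tau)\,d\tau=0.$

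*Proof.* Fix $\eta>0$. We work on one smooth flow $M=M^i$. Constants $C$ depend only on $m,\Lambda,K$ unless otherwise indicated. Terms $O(1)$ are independent of $i$ and $J$. We choose parameters in the order
$$\Lambda_1,\ B,\ R,\ \Lambda_2,\ \gamma,\ \delta,\ t_0,\ N.$$
We then let $i\to\infty$, and finally $J\to\infty$.

**Step 0: two counting estimates.** Let $t_0<0$ be close to $0$. Put $\ell_j=2^{-j}$ and $T_j=[t_0,-N^2\ell_j^2]$, discarding those $j$ for which $T_j$ is empty. Given a small $\delta$, cover $T_j$ by consecutive *windows* $I$ of length $\ell_j^2/\delta$. We always take $N$ large in terms of $\delta$.

Call $(y,I)$, and every point $(y,t)$ with $t\in I$, *noisy* in either of two cases:

* $|y|\ell_j>\delta^{m+3}|t|$ for some $t\in I$;
* $(y,I)$ is not $\delta$-quiet at scale $\ell_j$.

Then
$$\ell_j^{-2}\iint_{\rm noisy}\rho\le C(\delta)\big(h_j+e^{-c(\delta)N^2}\big),\qquad h_j:=\int_{2t_0}^{-\ell_j^2}\int|v|^2\rho\le C.\tag{5.1}$$
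The first case contributes the Gaussian tail. Outside the first case, $\rho$ varies by a bounded factor on $B_{\ell_j/\delta}(y)\times3I$, and we write $\rho(y,I)$ for any of its values there. Moreover $x^\perp/2|t|$ is too small to affect quietness. So failure of quietness forces $\iint|v|^2\ge c(\delta)\ell_j^m$ on this cylinder. A covering with bounded overlap gives (5.1).

Next let $s_j=S\ell_j$ with $0<S\le1/\delta$. For each $j\le J$ and each window, take any $(s_j/100)$-separated set of non-noisy $y$ satisfying $\operatorname{av}_I\int_{B_{s_j}(y)}|A|^{3/2}\ge a s_j^{m-3/2}$. Then
$$\sum_{j\le J}\sum_{I,\,y}s_j^{m-2}|I|\,\rho(y,I)\le Ca^{-4/3}J+O(1).\tag{5.2}$$
Indeed, half of each curvature integral comes from $\{|A|\ge ca^{2/3}/s_j\}$. So the sum is at most
$$\frac Ca\sum_{j\le J}s_j^{-1/2}\iint_{\{|A|\ge ca^{2/3}/s_j\}}|A|^{3/2}\rho .$$
On $\{f\le KJ\}$, sum the geometric series in $j$ and use (2.3). The rest is $O(1)$ by Lemma 2.2.

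**Step 1: a crude bound.** Put $\Lambda_1=\eta^{-3/4}$. Take $\beta,\kappa,\delta_1$ from Lemma 4.1, and write $\mathcal N=\mathcal N_\beta$. Define
$$n_j=\ell_j^{-2}\int_{T_j}\int_{\mathcal N\cap\{\ell_j/2<r\le\ell_j\}}\rho .$$
We claim that
$$\sum_{j\le J}n_j\le C_1J+O(1),\qquad C_1=C_1(\Lambda_1).\tag{5.3}$$

Use windows with $\delta=2^{-m-2}\delta_1$. The noisy points are controlled by (5.1). The points that violate the $\Lambda_1$ bound of Lemma 4.1 are controlled by (5.2).

At any other point $Y$ counted by $n_j$ we have $\operatorname{av}_I\int_{B_{c_0r(Y)}(y)}E\ge c(\kappa)\ell_j^{m-2}$. Otherwise (3.1) would make $Y$ slow, and Lemma 4.1 would give $Y\notin\mathcal N$. On these balls $r$ is comparable to $\ell_j$. So each point of the flow is used for boundedly many $j$, and $f\le CJ$ there by Lemma 2.2. Now (2.3) gives (5.3).

Choose $B$ with $C_12^{-\beta B}\le\eta$.

**Step 2: slow points.** Take $R$ from Lemma 4.2. Choose $\Lambda_2$ with $R^2\Lambda_2^{-4/3}\le\eta$, and then take $\gamma,\delta_2$ from that lemma. From now on the windows use a $\delta$ that is small in terms of all these constants.

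For $0\le b\le B+3$, put $\ell=\ell_{j+b}$. Let $n_{j,b}$ be $\ell^{-2}\iint\rho$, taken over the points of $\mathcal N\cap\{\ell/2<r\le\ell\}$ that are non-noisy and $(\gamma,I)$-slow for their window $I$ of level $j$.

By Lemma 4.1, each such point either violates the $\Lambda_1$ bound or satisfies (4.2). Points of the first kind are counted by (5.2). Cover those of the second kind by balls of radius $R\ell$ with $R\ell$-separated centres among them.

A ball with $\mathcal A>\Lambda_2$ contributes at most $CR^2(R\ell)^{m-2}|I|\rho(y,I)$. By Lemma 4.2, any other ball contributes at most $C\eta(R\ell)^{m-2}|I|\rho(y,I)$ and has $\mathcal A\ge\kappa_0$. Applying (5.2) to the three families gives
$$\sum_{j\le J}n_{j,b}\le C\big(\Lambda_1^{-4/3}+R^2\Lambda_2^{-4/3}+\eta\big)J+O(1)\le C\eta J+O(1).\tag{5.4}$$

**Step 3: a cutoff for the other points.** Fix $j$ and a window $I$, and use units in which $\ell_j=1$. Put $L=|I|=1/\delta$. Constants $C'$ may depend on $B$ and $\gamma$, but not on $\delta$.

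Let $\mathcal T$ be the set of non-noisy points in the window with $2^{-B}\le d\le1$. Put $\sigma=c_02^{-B}/50$, and take a maximal $\sigma$-separated set $\{y\}$ of positions of points of $\mathcal T$. In each $B_{10\sigma}(y)\times I$ the flow is one nearly static graph. Let $\bar f_y$ be the average of $f$ over the disc of radius $\sigma/2$ about $y$. With $I^-$ the first half of $I$, put
$$\gamma_y=\operatorname{av}_{t\in I^-}\frac{\bar f_y(t+L/2)-\bar f_y(t)}{L/2},\qquad E_y=\operatorname{av}_I\int_{B_{10\sigma}(y)}E .$$
By (3.1) and the Poincaré inequality,
$$|\gamma_y|\le C'(E_y+E_y^{1/2}),\qquad|\gamma_y-\gamma_{y'}|\le C'L^{-1}E_y^{1/2}\quad\text{if }|y-y'|\le4\sigma .\tag{5.5}$$
The factor $L^{-1}$ is the essential gain: over a long window, neighbouring points have nearly the same growth rate.

Let $\{\phi_y\}$ be a smooth partition of unity near the positions of $\mathcal T$, subordinate to the balls $B_{2\sigma}(y)$, with $\sum\phi_y\le1$ everywhere. Define the time-independent function
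$$\zeta=\sum_y\zeta_y\phi_y,\qquad\zeta_y=\min\{1,(2\gamma_y/\gamma-1)_+\}.$$
It has three properties.

* A point of $\mathcal T$ at which $\zeta<1$ is $(\gamma,I)$-slow, since some nearby $y$ has $\gamma_y<\gamma$.
* If $\zeta_y>0$, then $E_y\ge1/C'$. Hence $\zeta+|D\zeta|\le C'\sum E_y\mathbf 1_{B_{2\sigma}(y)}$. Also $|D\zeta|\le C'$.
* On $\mathcal T$, (5.5) improves this to $|D\zeta|\le C'L^{-1}\sum E_y\mathbf 1_{B_{2\sigma}(y)}$.

Put
$$\psi=\min(1,d^\beta),\qquad\psi_B=\min(2^{-\beta B},d^\beta),\qquad\Psi=1-(1-\zeta)\psi-\zeta\psi_B .$$
Then $0\le 1-\psi\le\Psi\le1-\psi+\zeta$. Huisken's formula, (4.1) and one integration by parts give
$$\frac d{dt}\int\Psi\rho\le C\beta\int_{\mathcal N\cap(\{d\le2^{-B}\}\cup\{d\le1,\,\zeta<1\})}d^{\beta-2}\rho+\int|D\zeta|\big(|\nabla(\psi-\psi_B)|+|H|+|D\log\rho|\big)\rho .\tag{5.6}$$

The gradient $\nabla(\psi-\psi_B)$ is bounded by $C'$, and it vanishes outside $\mathcal T$ and the noisy set. Since each $y$ is non-noisy, $\int_I\int_{B_{2\sigma}(y)}(|H|+|D\log\rho|)\le C$.

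Integrate the last term of (5.6) over $I$, and add $\int\zeta\rho$ at the start of $I$. By the properties above, the total is at most
$$C'\iint_{\rm noisy}\rho+C'\sum_yE_y\,\rho(y,I)\ \le\ C'\iint_{\rm noisy}\rho+C'\delta\int_I\int_{\bigcup B_{10\sigma}(y)}E\rho .\tag{5.7}$$
So the increase of $\int(1-\psi)\rho$ from the start of $I$ to any time in $I$ is at most (5.7) plus the time integral of the first term of (5.6).

**Step 4: summation.** Return to the original units, and write $\psi_j=\min(1,(d/\ell_j)^\beta)$. Sum over the windows and over $j\le J$. By (5.3), (5.4) and the choice of $B$, the first term of (5.6) contributes at most
$$C\sum_{j\le J}\Big(\sum_{b\ge B}\beta2^{-\beta b}n_{j+b}+\sum_{b\le B+3}\beta2^{-\beta b}n_{j,b}\Big)\le C\eta J+O(1),$$
apart from the noisy points.

On the balls in (5.7) we have $\ell_j/C'\le r\le C\ell_j$. So each point of the flow is used for at most $C'$ values of $j$. By Lemma 2.2 and (2.3), the last terms of (5.7) sum to at most $C'\delta J+O(1)$. Altogether,
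$$\sum_{j\le J}\sup_{t\in T_j}\int(1-\psi_j)\rho\le\sum_{j\le J}\int_{M_{t_0}\cap\{r\le\ell_j\}}\rho+\Big[C\eta+C'\delta+C'C(\delta)\big(h_J+e^{-c(\delta)N^2}\big)\Big]J+O(1).$$

Choose $\delta$ with $C'\delta\le\eta$. The quantity $\limsup_ih_J$ is at most the drop of the Gaussian area of the limit flow between times $2t_0$ and $0$. So we can choose $t_0$, and then $N$, to make the bracket at most $C\eta$.

By Lemma 2.1 we may also require the limit flow to be regular almost everywhere at time $t_0$. After $i\to\infty$, the first sum on the right is then $o(J)$.

Finally, $1-\psi_j\ge\frac12$ where $r\le2^{-1/\beta}\ell_j/5$. Apply this for $t\in[-4N^2\ell_j^2,-N^2\ell_j^2]$, and note that lower bounds for $r$ pass to the limit. With $a=2^{-1/\beta}/(10N)$ we obtain $\limsup\frac1T\int^T\mu_a\le C\eta$. ∎

## 6. Tangent flows

For a tame shrinker $\Sigma$, let $\omega(\Sigma)\le\infty$ be the least $\gamma$ for which $\Sigma$ is $\gamma$-stable, with $q=|x|^2/4$. The singular set has zero capacity, so $\omega>0$ unless $\Sigma$ is a hyperplane.

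By [CM, Theorems 0.17 and 9.36], a complete tame shrinker that is neither a hyperplane nor a cylinder has mean curvature of both signs, and
$$\omega(\Sigma)>\tfrac12.\tag{6.1}$$

We will also use a consequence of the Hopf lemma. A solution of a linear elliptic equation on a connected manifold that vanishes somewhere, but not identically, has a zero with nonzero gradient.

**Lemma 6.1** (compare [CMS, §2]). *Two distinct tame shrinkers cross transversally at some common smooth point.*

*Proof.* Their supports meet, by the Frankel property [CCMS, Corollary C.4]. By Ilmanen's maximum principle [I3, Theorem A], the intersection has positive codimension two measure. So it contains a point that is smooth for both. If they agreed near this point, they would agree everywhere, by analyticity and connectedness. Now apply the consequence of the Hopf lemma to the difference of their graphs. ∎

**Proposition 6.2.** *Theorem 1(b) holds for admissible $s$. Moreover, for each point and each $\epsilon$ there is $j$ such that all limits along $\mathcal G$ have $\omega\le j$ and contain a point of $\overline B_j$ with regularity scale at least $1/j$.*

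*Proof.* On the rescaled approximating flows, put
$$a_k=\lim_i\int_k^{k+1}\int_{B_k}\big(E\,\mathbf 1_{\{f\le2Kk\}}+|A|^{3/2}\big)e^{-|x|^2/4}\,d\tau,$$
passing to a subsequence so that the limits exist. By (2.3) and Lemma 2.2, $\sum_{k\le T}a_k\le CT$. The maximal inequality gives a set of $k$ of lower density at least $1-\epsilon/2$ on which
$$\sum_{k\le l<k+L}a_l\le CL/\epsilon\qquad\text{for all }L\le k.$$

Let $\mathcal G$ consist of those $\tau$ whose integer part lies in this set and which satisfy $\mu_{\alpha_l}(\tau)\le2^{-l}$ whenever $\tau\ge S_l$. By Proposition 5.1, we can choose $\alpha_l>0$ and $S_l$ so that the $l$-th condition removes at most $2^{-l-1}\epsilon T$ from every interval $[0,T]$. Then $\mathcal G$ has lower density at least $1-\epsilon$.

Let $V$ be a limit of $N_\tau\times\mathbb R$ along $\mathcal G$. Then $\operatorname{reg}_1V$ has full measure. It also contains a point $p_0$ for which $|p_0|$ and $1/r(p_0)$ are bounded independently of $V$.

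The dissipation after time $\tau$ tends to zero. So a diagonal choice, with $L\to\infty$ slowly, realizes $V$ as the limit of a static sequence on intervals $[\tau,\tau+L]$. Along it, $\operatorname{av}\int|A|^{3/2}$ is locally bounded. By Lemma 2.2 and (3.1), every $p\in\operatorname{reg}_1V$ has finite growth. The growth at $p_0$ is bounded independently of $V$.

By Proposition 3.2, each such $p$ lies on a tame shrinker $U_p\subset\mathbb R^{m+1}$ with $|U_p|\le V$. Two distinct ones would cross along an $(m-1)$-manifold, by Lemma 6.1. This would contradict Lemma 3.1(b). Hence $V=|U_{p_0}|$, and $\omega(U_{p_0})$ is at most the growth at $p_0$. Splitting off the factor $\mathbb R$ finishes the proof. ∎

## 7. Non-cylindrical singularities

Fix a metric for weak convergence. Let $\mathcal K_j$ be the set of tame shrinkers that satisfy the bounds of Proposition 6.2 and have distance at least $1/j$ from all hyperplanes and cylinders.

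The set $\mathcal K_j$ is compact. Indeed, Theorem W gives limits with small singular sets, Lemma 6.1 makes their smooth parts connected, and the regularity scale bound gives multiplicity one. The function $\omega$ is lower semicontinuous on $\mathcal K_j$. At a non-cylindrical singular point, the limits along $\mathcal G$ lie in some $\mathcal K_j$.

Put $\iota(\Sigma)=1$ if $\Sigma$ is invariant under $n-2$ independent translations, and $\iota(\Sigma)=0$ otherwise. This function is upper semicontinuous. No member of $\mathcal K_j$ is invariant under $n-1$ independent translations, since embedded shrinking curves are lines or circles. If $\iota(\Sigma)=1$, then $\Sigma$ is complete. So by (6.1),
$$2\omega>\iota\quad\text{on }\mathcal K_j.\tag{7.1}$$

Say that $X$ is *$(\mathcal K,\delta)$-close at scale $\ell$* if, for some admissible $s$, the flow $\ell^{-1}(\mathcal M^s-X)$ is $\delta$-close at negative times to the shrinking flow of a member of $\mathcal K$.

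**Lemma 7.1.** *Let $\mathcal K\subset\mathcal K_j$ be compact, let $\pi=\max_{\mathcal K}\iota$, and let $0<\theta<1$. There is $\delta>0$ with the following property. Any set of parabolic diameter at most $\ell$, whose points are $(\mathcal K,\delta)$-close at scale $\ell$, is covered by $C(n)\theta^{-(n-3+\pi)}$ sets of diameter at most $\theta\ell$.*

*Proof.* Suppose not. Rescale to $\ell=1$, centre at a point of the set, and let $\delta\to0$. Let $(x',t')$ be a point of the limit set. We obtain limit flows $\sqrt{-t}\,\Sigma$ and $x'+\sqrt{t'-t}\,\Sigma'$. They never cross transversally, because the flows $\mathcal M^s$ are disjoint or equal and the convergence is smooth at smooth points. Letting $t\to-\infty$ and using Lemma 6.1 gives $\Sigma'=\Sigma$.

Thus $ax'+\sqrt{1+a^2t'}\,\Sigma$ does not cross $\Sigma$ for small $a>0$. So $x'\cdot\nu$ has no zero with nonzero gradient. This function solves $(\mathcal L+|A|^2)(x'\cdot\nu)=0$. If it had no zeros, we would get $\omega\le0$. Hence it vanishes identically, and $\Sigma$ is invariant in the direction $x'$.

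If $t'\ne0$, the same reasoning shows that $x\cdot\nu$ does not change sign. This is impossible if $\Sigma$ is complete.

So for complete $\Sigma$, the limit set lies in a spatial subspace of dimension at most $n-3+\pi$. If $\Sigma$ has singular points, it has at most $n-7$ invariant directions. The limit set then lies in a subspace of parabolic dimension at most $n-5$. In both cases the required covering exists along the sequence, a contradiction. ∎

**Lemma 7.2.** *Let $b$ be continuous on $\mathcal K_j$ with $0<b<2\omega$. Let $0<\theta<1$ and $\tau_l=2l\log(1/\theta)$. Suppose that, at a point $X$ of $\mathcal M^s$, there are $G\subset\mathbb N$ and $\Sigma_l\in\mathcal K_j$ with $\operatorname{dist}(N_{\tau_l},\Sigma_l)\to0$ along $G$. Then for every approximating sequence, as $k\to\infty$,*
$$\liminf_i\iint_{M^i\cap P_{k\theta^k}(X)}w\ \ge\ \theta^{\,(n+3)k-\sum_{l\in G,\,l<k}b(\Sigma_l)+o(k)} .$$
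*Here $X$ is placed at height zero in $\mathbb R^{m+1}$.*

*Proof.* We use the rescaled flow and the normalized Gaussian measure. Let $\Theta$ be the density at $X$.

Let $\Sigma$ be a limit of the $\Sigma_l$. On the smooth part of $\Sigma\times\mathbb R$, choose a compactly supported $\psi$ with
$$\int\psi^2=1,\qquad Q:=\int\big(|A|^2\psi^2-|\nabla\psi|^2\big)>b(\Sigma)/2.$$
Given $\eta>0$, also choose a cutoff $0\le\phi\le1$ with $\int\phi^2\ge\Theta-\eta$ and $\int|\nabla\phi|^2\ll\eta^2$.

Whenever the flow is a sufficiently small graph over a compact connected set containing both supports, the equation for $f$ gives
$$\frac d{d\tau}\int f\psi^2\ge Q-\eta,\qquad\frac d{d\tau}\int f\phi^2\le(1+\eta)\int E\phi^2+\eta .$$
By the Harnack inequality, each of these two normalized averages of $f$ at time $\tau$ is at most the other at time $\tau+1$, plus a constant. So for small $\eta$ and all large $L$,
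$$\int_\tau^{\tau+L}\int E\phi^2\ge\tfrac12\Theta\,L\,b(\Sigma_l).$$
This holds when $\tau\in[\tau_l,\tau_{l+1}]$, $\Sigma_l$ is near $\Sigma$, $l$ is large, and then $i$ is large. By compactness, one $L$ serves for all large $l\in G$. By Lemma 2.2, $f\le C\tau$ on the regions used.

Average this inequality over $\tau$. Then apply (2.3) from rescaled time $\sqrt{\tau_k}$, with $a=C\tau_k$. The dissipation term is $o(k)$. For $\tau\in[\tau_k,\tau_k+1]$ and large $i$ we get
$$\int\min(f,a)\ge\Theta\log(1/\theta)\sum_{l\in G,\,l<k}b(\Sigma_l)-o(k).$$
Restricting to $B_k$ loses $o(k)$, and $B_k$ has mass $\Theta+o(1)$. Apply Jensen's inequality to $w=e^f$. Undoing the rescaling gives the factor $\theta^{(m+2)k}=\theta^{(n+3)k}$. ∎

**Proof of Theorem 1(c).** Fix $\mathcal K'=\mathcal K_{j'}$. By (7.1) and compactness, there is $g\in(0,1)$ with $2\omega>\iota+g$ on $\mathcal K'$. Put $\epsilon=g/72$, and fix $\mathcal K=\mathcal K_j\supset\mathcal K'$.

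Let $\mathcal B_s$ be the set of points of $\mathcal M^s$ with two properties:

* along some set $\mathcal G'$ of lower density at least $\frac12$, all limits of $N_\tau$ lie in $\mathcal K'$;
* along some set $\mathcal G\supset\mathcal G'$ of lower density at least $1-\epsilon$, all limits lie in $\mathcal K$.

By Proposition 6.2, every non-cylindrical singular point lies in $\mathcal B_s$ for one of the countably many pairs $(j',j)$. So it suffices to treat one pair.

By semicontinuity, there is a continuous function $b$ on $\mathcal K$ with $\iota+g\mathbf 1_{\mathcal K'}<b<2\omega$. Put
$$\mathcal K^0=\{b\le1\}\cup\big(\mathcal K'\cap\{b\le1+g\}\big),\qquad\mathcal K^1=\mathcal K .$$
The set $\mathcal K^0$ is compact, and $\iota=0$ on it. Let $\pi=0$ on $\mathcal K^0$ and $\pi=1$ elsewhere. Then $b\ge\pi+g\mathbf 1_{\mathcal K'}$. Let $\theta$ be small, to be fixed below, and take $\delta$ from Lemma 7.1 for both $\mathcal K^0$ and $\mathcal K^1$.

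A *word* of length $k$ is a sequence $(\pi_l)_{l<k}$ in $\{0,1,*\}$ with at most $2\epsilon k$ stars. Let $|\pi|$ be its number of ones. Consider the points, over all admissible flows, that are $(\mathcal K^{\pi_l},\delta)$-close at scale $\theta^l$ whenever $\pi_l\ne*$. Iterate Lemma 7.1, using the trivial bound $C\theta^{-(n+3)}$ at each star. This covers these points by at most
$$C\,C(n)^k\,\theta^{-(n-3)k-|\pi|-12\epsilon k}$$
sets $Q$ of diameter at most $\theta^k$.

Let $Q^*\subset\mathbb R^{m+1}\times\mathbb R$ be the parabolic $k\theta^k$-neighbourhood of $Q$. Define
$$Y^i_Q(s)=\theta^{-(n+3)k+|\pi|+gk/3}\iint_{M^{\varepsilon_i,s}\cap Q^*}w .$$
Let $Y^i_k$ be the sum of the $Y^i_Q$ over all words of length $k$ and all their sets $Q$. Each $Q^*$ has volume at most $C(k\theta^k)^{n+4}$. So (2.2) gives
$$\int\theta^{(n-4)k}\,Y_k^i(s)\,ds\le Ck^{n+4}\big(3C(n)\theta^{g/6}\big)^k .$$
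Fix $\theta$ so that the right side is summable in $k$. By Fatou's lemma, almost every $s$ has an approximating sequence along which $\sum_k\theta^{(n-4)k}Y^i_k(s)$ is bounded.

For such $s$, let $\mathcal Q_k$ be the collection of sets $Q$ at stage $k$ with $\liminf_iY^i_Q(s)\ge1$ along that sequence. Then
$$\sum_k\theta^{(n-4)k}\,\#\mathcal Q_k<\infty.\tag{7.2}$$

Now let $X\in\mathcal B_s$. Let $G$ be the set of sufficiently large $l$ for which $[\tau_l,\tau_{l+1}]$ meets $\mathcal G$. The rescaled flow is asymptotically constant on intervals of bounded length. So there are $\Sigma_l\in\mathcal K$ as in Lemma 7.2, and we may take $\Sigma_l\in\mathcal K'$ when the interval meets $\mathcal G'$.

Put $\pi_l=\pi(\Sigma_l)$ for $l\in G$, and $\pi_l=*$ otherwise. For large $k$ this is a word, $X$ lies in one of its sets $Q$, and
$$\sum_{l\in G,\,l<k}b(\Sigma_l)\ge|\pi|+\tfrac25gk .$$
Lemma 7.2 shows that $Q\in\mathcal Q_k$ for all large $k$.

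If $n\le4$, then (7.2) forces $\mathcal Q_k=\emptyset$ for large $k$, so $\mathcal B_s$ is empty. If $n\ge5$, the tails of (7.2) show that $\mathcal B_s$ has zero $(n-4)$-dimensional measure. ∎

## 8. Uniqueness and the Allen–Cahn limit

**Proof of Theorem 1(a).** By White's stratification [Wh1], the cylindrical points have parabolic dimension at most $n-1$. With (c), this gives the dimension bound. In view of Lemma 2.1, only uniqueness remains.

Let $\mu_t$ be the measures of $\mathcal M^s$. Let $\mu'_t$ be any integral Brakke flow with $\mu'_0=\mathcal H^n\llcorner\Gamma^s$. By the avoidance principle [I2], it is supported in $\{u=s\}$. So $\mu'_t=\vartheta\mu_t$ for almost every $t$, with $\vartheta$ integer valued.

On the regular set, $\vartheta$ is locally constant in space by the constancy theorem, and nonincreasing in time by Brakke's inequality. Hence $(\vartheta-1)_+\mu_t$ vanishes for small $t$ and satisfies Brakke's inequality away from the singular set.

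The singular set is compact and has zero $n$-dimensional parabolic measure. So there are cutoffs $\phi\to1$, vanishing near it, with
$$\iint(|D\phi|^2+|\partial_t\phi|)\,d(\mu_t+\mu'_t)\,dt\to0.$$
Testing Brakke's inequality with $\phi^2$ gives $\vartheta\le1$.

If $\mu'$ is unit-regular, then $\vartheta$ is also locally constant in time. The same argument, applied to $(1-\vartheta)\mu_t$, gives $\vartheta=1$. ∎

**Proof of Corollary 3.** Every subsequential limit of the normalized energy measures is an integral Brakke flow $\mu'_t$ starting from $\Gamma^s$ [I1, T]. We have just shown that $\mu_t'\le\mu_t$.

By [ESS], $p_\varepsilon$ converges to the two different wells on $\{u>s\}$ and $\{u<s\}$. Since $s$ is not a local extreme value of $u$, each regular sheet separates these two sets. The Modica–Mortola lower bound then gives $\mu'_t\ge\mu_t$. ∎
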